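\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
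\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Super-multiplicativity of ideal norms\\ in embedding dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a subring of a number field. We prove that $N(IJ)\geq N(I)N(J)$ for all non-zero ideals $I$ and $J$ as soon as the \emph{maximal} ideals of $R$ can be generated by $3$ elements. Marseglia obtained this inequality when \emph{all} ideals can be so generated. Our result applies to every ring $\Z[\alpha,\beta]$, whatever its degree. We also prove the converse for rings whose ideals can be generated by $4$ elements. Both numbers are optimal.
\end{abstract}

\section{Introduction}
Let $R$ be a \emph{number ring}, by which we mean a subring of a number field that is not itself a field. A non-zero ideal $I$ of $R$ has a finite norm $N(I)=[R:I]$. The norm is multiplicative only when $R$ is Dedekind, but many other number rings satisfy $N(IJ)\geq N(I)N(J)$ for all non-zero $I$ and $J$. Following Marseglia \cite{Mar}, we call such rings \emph{super-multiplicative}.

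Write $g(R)$ for the least $n$ such that every ideal of $R$ has $n$ generators. The main theorem of \cite{Mar} says that $g(R)\leq 3$ if and only if all the rings between $R$ and its normalization $\tilde R$ are super-multiplicative. When $g(R)\geq4$ it does not decide whether $R$ itself is super-multiplicative, and both behaviors occur \cite[Examples 3.4 and 5.9]{Mar}. Even monogenic orders are left open: if $\theta$ is an algebraic integer of degree $n$ and $p$ is a prime, the fractional ideal $\Z[\theta]$ of $\Z[p\theta]$ needs $n$ generators.

We show that it is enough to bound the number of generators of the maximal ideals.

\begin{theorem}\label{mainthm}
For a number ring $R$ consider the conditions:
\begin{enumerate}[label=\upshape(\roman*), leftmargin=*, widest=iii]
\item every maximal ideal of $R$ can be generated by $3$ elements;
\item $N(\Ann M)\leq \#M$ for every finite $R$-module $M$;
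\item $R$ is super-multiplicative.
\end{enumerate}
Then {\upshape(i)} and {\upshape(ii)} are equivalent, and they imply {\upshape(iii)}. If $g(R)\leq 4$, all three are equivalent.
\end{theorem}

\begin{corollary}\label{cor:main}
For all algebraic numbers $\alpha$ and $\beta$ the ring $\Z[\alpha,\beta]$ is super-multiplicative. An order of degree $4$ is super-multiplicative if and only if it is not of the form $\Z+pR'$, with $R'$ an order and $p$ a prime.
\end{corollary}

The number $3$ in (i) cannot be increased, by \cite[Example 3.4]{Mar}. Neither can the number $4$ in the last assertion, by Example \ref{ex:degree5}. We do not classify the super-multiplicative rings with $g(R)\geq5$ that fail (i).

We deduce Theorem \ref{mainthm} from two local statements, in which $l$ denotes length.

\begin{theorem}\label{thm:first}
Let $A$ be a Noetherian local ring with perfect residue field of characteristic $p>0$, whose maximal ideal can be generated by $3$ elements. Then
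\[ l(A/\Ann M)\leq l(M) \]
for every $A$-module $M$ of finite length. If moreover $A$ is a number ring, then $l(A/IJ)\geq l(A/I)+l(A/J)$ for all non-zero ideals $I$ and $J$.
\end{theorem}

\begin{theorem}\label{thm:second}
Let $R$ be a local number ring with maximal ideal $\fm$ and residue field $k$. If $\dim_k\fm/\fm^2=g(R)\geq4$, then $R$ is not super-multiplicative.
\end{theorem}

The first inequality of Theorem \ref{thm:first} has a long history for algebras over a field. For two generators it is Gerstenhaber's theorem on commuting matrices \cite{Ger}, which Wadsworth \cite{Wad} extended to more general rings. For three generators it is known as the Gerstenhaber problem. Bergman \cite{Ber} discusses it in terms of lengths, and Luo, Song and Zeng \cite{LSZ} prove it over a field up to a factor $2$. We use none of these results. Number rings require mixed characteristic, and the ramified case, where $p$ lies in the square of the maximal ideal, accounts for most of our work.

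Section \ref{sec:prelim} relates annihilators to products of ideals and collects the tools. Section \ref{sec:two} treats $\Z[\alpha,\beta]$ by a short argument with matrices. Theorems \ref{thm:first} and \ref{thm:second} are proved in Sections \ref{sec:first} and \ref{sec:second}.

\section{Preliminaries}\label{sec:prelim}
Rings are commutative with unit. For a module $M$ of finite length over a ring $A$ we put
\[ a(M)=l(A/\Ann M), \]
and $M[x]$ denotes the kernel of $x\in A$ on $M$. We have $a(M_1\oplus M_2)\leq a(M_1)+a(M_2)$. If $M$ is cyclic then $a(M)=l(M)$, and by Matlis duality the same holds if $M$ has simple socle.

Norms are products of local norms, and a number ring is super-multiplicative exactly when all its localizations are. The inequality makes sense for fractional ideals and is unaffected by scaling them. See \cite[Section 2]{Mar} for these facts.

\begin{lemma}\label{lem:product}
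Let $R$ be a local number ring such that $a(M)\leq l(M)$ for all finite $R$-modules $M$. Then $l(R/IJ)\geq l(R/I)+l(R/J)$ for all non-zero ideals $I$ and $J$.
\end{lemma}
\begin{proof}
Pick $0\neq c\in J$. The completion $\hat R$ is a $\Z_p$-order in a product of $p$-adic fields. Let $\hat R^\dagger$ be its trace dual, choose $j$ with $p^j\hat R^\dagger\subseteq cI\hat R$, and put $\fq=R\cap p^j\hat R^\dagger\subseteq cI$. The pairing $(b,b')\mapsto p^{-j}\Tr(bb')\in\Q_p/\Z_p$ on $R/\fq$ is perfect. Hence $l(R/(\fq:_RH))=l(H/\fq)$ for every ideal $H\supseteq\fq$.

As $\fq\subseteq cI$, we have $(\fq:_RJ)\subseteq I$. The module $M=I/(\fq:_RJ)$ has annihilator $(\fq:_RIJ)$, so
\[ l(IJ/\fq)=a(M)\leq l(M)=l(J/\fq)-l(R/I). \]
Thus $l(R/I)\leq l(J/IJ)$, as required.
\end{proof}

The next lemma is the standard argument behind Rees valuations. Valuations are denoted by $v$. The \emph{center} of a homomorphism to a valuation ring is the preimage of the maximal ideal.

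\begin{lemma}\label{lem:rees}
Let $C$ be a domain of finite type over $\Z$, let $\pi,f\in C$, and let $\theta$ be a real number. Let $\xi_0$ be a homomorphism from $C$ to a valuation ring of rank $1$, with $0<v(\xi_0\pi)<\infty$ and $v(\xi_0f)\leq\theta\, v(\xi_0\pi)$. Then there is an injection $\xi$ of $C$ into a complete discrete valuation ring with algebraically closed residue field such that $v(\xi f)\leq\theta\,v(\xi\pi)$, and whose center $\fP$ contains $\pi$, is contained in the center of $\xi_0$, and satisfies $\dim C/\fP=\dim C-1$.
\end{lemma}
\begin{proof}
Let $\fc$ be the center of $\xi_0$. The normalization $\tilde C$ is finite over $C$. Among the valuations given by the height one primes of $\tilde C_\fc$ containing $\pi$, choose one minimizing $v(f)/v(\pi)$, and write the minimum as $i/j$ with $j>0$. Then $f^j/\pi^i$ lies in the normal ring $\tilde C_\fc$. Applying $\xi_0$ to an integral equation of this element over $C_\fc$ gives $i/j\leq\theta$. Now complete the chosen valuation ring and enlarge its residue field. The assertion on dimensions holds for a height one prime of $\tilde C$, and passes to $C$ by finiteness.
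\end{proof}

We will bound dimensions by counting points. By the Lang--Weil estimate, a constructible set over $\F_p$ with $O(t^n)$ points over $\F_t$, for all powers $t$ of $p$, has dimension at most $n$. The following count uses the induction of Ellingsrud and Lehn \cite{EL}, in a form valid in mixed characteristic.

\begin{lemma}\label{lem:mass}
Let $T$ be a regular local ring of dimension $2$ with residue field $k=\F_t$. Then
\[ \sum_H\frac1{\#\Aut H}\leq 2^rt^{-2}, \]
where $H$ runs over the isomorphism classes of non-cyclic $T$-modules of length $r\geq1$. The same holds for the modules of length $r$ whose socle is not simple.
\end{lemma}
\begin{proof}
Let $\mu(H)$ be the minimal number of generators of $H$, and put $b_j=\sum_{l(H)=j}t^{\mu(H)}/\#\Aut H$. For $H'$ of finite length the Koszul complex gives
\[ \#\Ext^1(k,H')/\#\Hom(k,H')=\#\Ext^2(k,H')=t^{\mu(H')}. \]
Counting the surjections $H\to k$, weighted by automorphisms, first by their source and then by their kernel, we get
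\[ \sum_{l(H)=j}\frac{t^{\mu(H)}-1}{\#\Aut H}=\sum_{l(H')=j-1}\frac{\#\Ext^1(k,H')}{\#\Hom(k,H')\,\#\Aut H'}=b_{j-1}. \]
For $j\geq1$ the left side is at least $b_j/2$. As $b_0=1$, we get $b_r\leq2^r$. This gives the first claim, and Matlis duality gives the second.
\end{proof}

For a perfect $\F_p$-algebra $B$ we write $W(B)$ for the Witt vectors, $W_n(B)=W(B)/p^n$, and $[b]$ for the Teichm\"uller lift of $b\in B$. Call a $W(B)$-module \emph{admissible} if it is finitely presented, killed by a power of $p$, and of projective dimension at most $1$.

\begin{theorem}[{Bhatt--Scholze \cite[Theorem 1.1, Sections 5 and 8]{BS}}]\label{thm:BS}
To each admissible $W(B)$-module $Q$ one can attach an invertible $B$-module $\det Q$. It is multiplicative in short exact sequences and is the usual determinant on finite projective $B$-modules, all compatibly with isomorphisms and base change.

The functor of admissible quotients of $W(B)^n$ having length $\lambda$ at every point of $\Spec B$ is represented by the perfection $G_{n,\lambda}$ of a projective $\F_p$-scheme. The determinant of the universal quotient is ample on $G_{n,\lambda}$.
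\end{theorem}

\section{The case of $\Z[\alpha,\beta]$}\label{sec:two}
This section is logically independent of the following ones. It shows the method in a setting where matrices suffice: a counterexample would have to move in a family of codimension one, and Lemma \ref{lem:mass} leaves no room for such a family.

\begin{proposition}\label{prop:two}
Let $V$ be a complete discrete valuation ring with algebraically closed residue field. Then $a(M)\leq l(M)$ for every $V[y,z]$-module $M$ of finite length over $V$.
\end{proposition}
\begin{proof}
Let $r$ be the least number of generators over $V$ of a counterexample, for varying $V$. Let $\Phi,Y,Z$ be $r\times r$ matrices of indeterminates and $\pi=\det\Phi$. Let $C$ be the ring generated by the entries of
\[ \Phi,\quad Y,\quad Z,\quad Y'=\Phi^{-1}Y\Phi,\quad Z'=\Phi^{-1}Z\Phi,\quad X=\Phi^{-1}(YZ-ZY). \]
It is a domain of dimension $3r^2+1$. A homomorphism $\xi:C\to V$ with $\xi\pi\neq0$ makes $M=\coker\Phi$ a $V[y,z]$-module of length $v(\xi\pi)$, and every module of finite length with $r$ generators over $V$ arises in this way. The $V$-module
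\[ \Mat_r(V)\Big/\Bigl(\Phi\Mat_r(V)+\sum_{i,j<r}VY^iZ^j\Bigr) \]
has length $r\,l(M)-a(M)$. So $M$ is a counterexample exactly when $v(\xi f)<(r-1)v(\xi\pi)$ for some maximal minor $f\in C$ of this presentation. By Lemma \ref{lem:rees} there is a counterexample whose center $\fP$ has $\dim C/\fP=3r^2$.

Let $\varpi$ be a uniformizer. By minimality of $r$ we have $\Phi\equiv0\bmod\varpi$, and $M$ is indecomposable, hence supported at one point. Modulo $\varpi$, the pairs $(Y,Z)$ and $(Y',Z')$ describe $M/\varpi M$ and $M[\varpi]$. They are therefore commuting pairs which become nilpotent after subtracting one and the same pair of scalars. Moreover the first module is not cyclic and the second does not have simple socle. These conditions define a constructible set of tuples $(Y,Z,Y',Z',X)$ over $\Z$. By Lemma \ref{lem:mass} it has at most
\[ t^2\cdot\bigl(2^rt^{r^2-2}\bigr)^2\cdot t^{r^2}=4^rt^{3r^2-2} \]
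points over each finite field $\F_t$. Hence $\dim C/\fP\leq3r^2-1$, a contradiction.
\end{proof}

Tensoring a finite $\Z_p[y,z]$-module with $W(\overline\F_p)$ and applying Lemma \ref{lem:product}, we see already that $\Z[\alpha,\beta]$ is super-multiplicative.

\section{Proof of Theorem \ref{thm:first}}\label{sec:first}
We first study counterexamples that are minimal in a suitable sense. We then place one of them in a family of finite type over $\F_p$, where Theorem \ref{thm:BS} replaces the minors of Section \ref{sec:two}. A point count concludes the proof.

\begin{definition}
A \emph{frame} is a complete regular local ring $S$ of dimension $3$, with algebraically closed residue field $k$ of characteristic $p$, together with a regular system of parameters $x,y,z$. For an $S$-module $M$ of finite length put $\rho_j(M)=l(x^jM/x^{j+1}M)$. This sequence is non-increasing. The \emph{width} of $M$ is $\rho_0(M)=l(M/xM)=l(M[x])$.
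\end{definition}

By Cohen's structure theorem the frames are the rings
\[ W(k)[[x,y,z]]/(p-h),\qquad h\in(x,y,z). \]
If $p\in(y,z)S$, we can take $h\in(y,z)$. The completion of the ring $A$ of Theorem \ref{thm:first} is a quotient of a ring of this shape with $k$ perfect, and passing to $\overline k$ changes neither $l(M)$ nor $a(M)$. In view of Lemma \ref{lem:product}, it suffices to prove $a(M)\leq l(M)$ over frames.

Suppose for the rest of the section that this fails. Let $r$ be the least width of a counterexample, over all frames. Fix $\delta>0$ such that some counterexample of width $r$ satisfies
\begin{equation}\label{eq:bad}
a(M)\geq(1+\delta)\,l(M).
\end{equation}
A non-zero module over a frame is \emph{bad} if it satisfies \eqref{eq:bad} and has width at most $r$, hence exactly $r$. Fix an integer $\kappa>\max(3r^2/\delta,\,4r^2)$ and put
\[ L=4r\kappa,\qquad j_0=\kappa2^\kappa. \]

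\begin{lemma}\label{lem:basechange}
Let $S$ be a frame and $\gamma:S\to V$ a local homomorphism to a complete discrete valuation ring with algebraically closed residue field, with $e=v(\gamma x)$ finite. There is a frame $S'$ with parameters $u,y,z$, flat over $S$, such that $x\in u^e(1+uS')$ and $\gamma$ extends to a surjection $S'\to V$ sending $u$ to a uniformizer. Its kernel is $\fp=(y',z')$, where $u,y',z'$ is a regular system of parameters. If $M$ is bad, then $M'=M\otimes_SS'$ is bad and $l(M')=e\,l(M)$.
\end{lemma}
\begin{proof}
Let $k'$ be the residue field of $V$. The canonical map $W(k')\to V$ extends to a surjection $W(k')[[u]]\to V$ sending $u$ to a uniformizer. After rescaling the uniformizer, $\gamma x$ is the image of $u^e\epsilon$ with $\epsilon\equiv1\bmod u$. Put
\[ S'=W(k')[[u,y,z]]/(p-h(u^e\epsilon,y,z)) \]
and map $x$ to $u^e\epsilon$. The maps $S\to S'$ and $S/xS\to S'/uS'$ are local maps between regular rings of equal dimension, with closed fibers of length $e$ and $1$. So they are flat. Hence $l$ and $a$ are multiplied by $e$, and the width is unchanged. The description of $\fp$ holds because $S'/\fp$ is regular with parameter $u$.
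\end{proof}

\begin{lemma}\label{lem:stable}
Let $M$ have length $n$ and width at most $r$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item For every submodule $H$ we have $a(M)\leq a(M/H)+r\,l(H)$.
\item If $\rho_j(M)<r$, then $a(M)\leq n+r^2j$.
\item If $M$ is bad and $i+j\leq3n/\kappa$, then multiplication by $x^j$ is a bijection $x^iM/x^{i+1}M\to x^{i+j}M/x^{i+j+1}M$.
\end{enumerate}
\end{lemma}
\begin{proof}
The module $M$ has $r$ generators, so $\Ann(M/H)/\Ann M$ embeds in $\Hom(M,H)\subseteq H^r$. This gives (1). For (2) take $H=M[x^j]$, which has length at most $rj$. The quotient $M/H\simeq x^jM$ has width less than $r$, so $a(M/H)\leq n$. In (3) we have $r^2(i+j)<\delta n$. By (2) both sides have length $r$, and the map is surjective.
\end{proof}

The next lemma is a uniform version of Fitting's lemma.

\begin{lemma}\label{lem:fitting}
Let $M$ be bad of length $n$, and let $f\in S$ satisfy $l(M/fM)\geq n/(4r)$. Then $f^{j_0}M=0$.
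\end{lemma}
\begin{proof}
For some $j\in\{1,2,4,\dots,2^{\kappa-1}\}$ the number $s=l(f^jM/f^{2j}M)$ is at most $n/\kappa$. Put $M_1=M/f^jM$ and $M_2=f^jM$. Both are quotients of $M$. The map $M\to M_1\oplus M_2$, $m\mapsto(m,f^jm)$, has kernel and cokernel of length $s$. Therefore
\[ a(M)\leq a(M_1)+a(M_2)+rs \]
and
\[ (s+1)\,\rho_s(M_1\oplus M_2)\leq l\bigl((M_1\oplus M_2)\otimes S/x^{s+1}S\bigr)\leq(s+1)r+s. \]
So $\rho_s(M_1)+\rho_s(M_2)\leq r$. If both terms were less than $r$, Lemma \ref{lem:stable}(2) would give $\delta n\leq3r^2s\leq3r^2n/\kappa$, which is false. Hence one term vanishes, that is, $x^s$ kills $M_1$ or $M_2$. It does not kill $M_1$, because $l(M_1)\geq n/(4r)>rs$. Thus $x^sf^jM=0$.

By Lemma \ref{lem:stable}(3), no element of $x^iM\setminus x^{i+1}M$ with $i\leq n/\kappa$ is killed by $x^s$. So $f^jM\subseteq x^iM$ for some $i>n/\kappa$, and $f^{j\kappa}M\subseteq x^nM=0$.
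\end{proof}

Choose $q_0\geq\max(p^r,2j_0)$ such that $p^{4j_0}$ divides $\binom qi$ whenever $q\geq q_0$ is a power of $p$ and $0<i<2j_0$.

\begin{lemma}\label{lem:scalar}
Let $S$ be a frame with $p\in(y,z)$, and let $M$ be bad of length $L\sigma$, with $\sigma$ an integer. Let $q\geq q_0$ be a power of $p$ such that $(y^q,z^q)M\subseteq x^\sigma M$. Then there are $\alpha,\beta\in k$ with
\[ (y^q-[\alpha]x^\sigma)M\subseteq x^{\sigma+1}M,\qquad (z^q-[\beta]x^\sigma)M\subseteq x^{\sigma+1}M. \]
\end{lemma}
\begin{proof}
Let $\fa=\Ann M$. Since $l(M/x^{3\kappa\sigma}M)\leq3r\kappa\sigma<l(M)$, we have $x^{3\kappa\sigma}\notin\fa$. By the Brian\c con--Skoda theorem for regular rings \cite{LS}, the integral closure of $\fa^3$ lies in $\fa$. So $x^{\kappa\sigma}$ is not integral over $\fa$. The valuative criterion gives an injective $\gamma:S\to V$ as in Lemma \ref{lem:basechange} with $v(\fa V)>e\kappa\sigma$. We use the notation of that lemma.

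The zeroth Fitting ideal of $M$ lies in $\fa$, so
\begin{equation}\label{eq:long}
l(M'/\fp M')=l(M\otimes_SV)>e\kappa\sigma=l(M')/(4r).
\end{equation}
Lemma \ref{lem:fitting}, applied to $y'$ and $z'$, gives $\fp^{2j_0}M'=0$. Let $\nu=\min(v(\gamma y),v(\gamma z))$. The $V$-module in \eqref{eq:long} has $r$ generators, so it has a cyclic summand of length greater than $e\sigma$. The hypothesis on $y^q$ and $z^q$ then forces $q\nu\geq e\sigma$.

Write $y=u^\nu c+\eta$ with $c\in S'$ and $\eta\in\fp$. As $p\in(y,z)\subseteq u^\nu S'+\fp$, we have $p^{4j_0}\in u^{2j_0\nu}S'+\fp^{2j_0}$. The binomial formula and the choice of $q_0$ give
\begin{equation}\label{eq:binomial}
y^q\equiv u^{q\nu}c^q\pmod{u^{q\nu+1}S'+\fp^{2j_0}}.
\end{equation}
Let $\fm'$ be the maximal ideal of $S'$ and $\bar c\in k'$ the residue of $c$. Since $q\geq p^r$, we have $c^q\equiv[\bar c^{\,q}]\bmod(\fm')^r$, and $(\fm')^r$ kills $M'/uM'$.

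By Lemma \ref{lem:stable}(3) there is a unique endomorphism $\Theta$ of $M/xM$ such that $y^q=x^\sigma\Theta$ as maps $M/xM\to x^\sigma M/x^{\sigma+1}M$. Its base change to $M'/uM'$ is the analogous endomorphism for $M'$ and $u^{e\sigma}$. By \eqref{eq:binomial} the latter is multiplication by $[\alpha]$, where $\alpha=\bar c^{\,q}$ if $q\nu=e\sigma$ and $\alpha=0$ otherwise. Reducing modulo the maximal ideal shows that $\alpha\in k$, and faithful flatness gives $\Theta=[\alpha]$. The argument for $z$ is the same.
\end{proof}

\begin{lemma}\label{lem:start}
There is a bad module $M_0$, of length divisible by $L$, over a frame $S_0$ with $p\in(y,z)$.
\end{lemma}
\begin{proof}
Let $M$ be bad of length $n$ over $S$. If $x\in\sqrt{pS}$, then $\sqrt{pS}=xS$, and we replace $x$ by $x+y^{n+1}$, which acts on $M$ in the same way. So we may assume $x\notin\sqrt{pS}$. Then there is a prime $\fq$ with $p\in\fq$, $x\notin\fq$ and $\dim S/\fq=1$. The normalization of $S/\fq$ is a ring $k[[\varpi]]$. Apply Lemma \ref{lem:basechange} to $S\to k[[\varpi^{1/L}]]$, and take $u,y',z'$ as the new parameters.
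\end{proof}

We now construct the family. Write $l(M_0)=L\sigma_0$. Fix a power $q\geq\max(q_0,l(M_0))$ of $p$, and an integer $s>r$ such that $M_0$ has a presentation with $r$ generators and $s$ relations. Put
\[ d=qL+r,\qquad m=2r+s,\qquad \lambda=rd^2. \]
Let $B$ be a perfect $\F_p$-algebra, and let $h\in W_{2d}(B)[y,z]$ have no constant term and degree less than $d$ in each variable. Define
\[ \Lambda(B)=W_{2d}(B)[y,z]/(y^d,z^d,p-h). \]
Lifting $h$ and using $W(B)$ gives the same ring, since $h^{2d}\in(y^d,z^d)$. On the monomials $y^iz^j$ with $i,j<d$, ordered by degree, $p-h$ acts by a triangular matrix with diagonal entries $p$. Hence $\Lambda(B)$ has a \emph{monomial filtration}, whose $d^2$ successive quotients are free $B$-modules of rank $1$ with the monomials as bases. In particular $\Lambda(B)$ is admissible, and each of its elements is uniquely a sum $\sum[b_{ij}]y^iz^j$.

Let $B_0$ be the polynomial ring over $\F_p$ in the following variables:
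\begin{itemize}
\item the Witt coordinates of the coefficients of $h$, say $n_0$ in number;
\item the $m\lambda$ coordinates $b_{ij}$ of the entries of three matrices $E_1,E_2,E_3$ over $\Lambda$, of sizes $r\times r$, $r\times r$ and $r\times s$;
\item one more variable $\pi$.
\end{itemize}
From now on $B$ is the perfection of $B_0$. Consider
\[ w=\bigl(\,y^q-[\pi]E_1\ \big|\ z^q-[\pi]E_2\ \big|\ E_3\,\bigr):\Lambda(B)^m\longrightarrow\Lambda(B)^r. \]
Let $w':\Lambda(B)^{mr+1}\to(\Lambda(B)^r)^r$ consist of $r$ copies of $w$ and the map $1\mapsto(e_1,\dots,e_r)$, where the $e_i$ are the standard basis vectors. Both maps are surjective over the open set $U\subseteq\Spec B$ where $w\bmod(y,z)$ has rank $r$. As $s>r$, the complement of $U$ has codimension at least $2$.

An \emph{arc} is a homomorphism
\[ \xi:B\longrightarrow V_\infty=\bigcup_ik[[\varpi^{1/p^i}]], \]
with $k$ algebraically closed, such that $0<v(\xi\pi)<\infty$ and the generic point of $\Spec V_\infty$ maps to $U$. The ring $W_{2d}(V_\infty)$ is the union of the rings $W_{2d}(k)[[x]]$ with $x=[\varpi^{1/p^i}]$, because this union is a flat lift of $V_\infty$ to $\Z/p^{2d}$. It is free over each of them.

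For large $i$, the images of $h$, $[\pi]$ and $E_1,E_2,E_3$ are defined over $W_{2d}(k)[[x]]$. Lifting $h$ then gives a frame $S$ with $p\in(y,z)$ such that $\Lambda(V_\infty)$, with these data, is the base change of $\Lambda_S=S/(y^d,z^d)$. We call this a \emph{model} of the arc. Given a model we normalize $v$ by $v(\varpi^{1/p^i})=1$ and put
\[ P_1=w(\Lambda_S^m)\subseteq P_0=\Lambda_S^r,\qquad M=P_0/P_1. \]
The element $x$ is a non-zero-divisor on $P_0$, and $M$ has finite length. The cokernel of $w'$ over $\Lambda_S$ is $M^r/S(e_1,\dots,e_r)$, which has length $r\,l(M)-a(M)$. Using the monomials as generators, we regard quotients of $\Lambda^m$ as quotients of $W^{md^2}$, and we put $G=G_{md^2,\lambda}$.

\begin{lemma}\label{lem:minors}
There are positive integers $c,c'$ and finitely many $f_i,f'_j\in B_0$ such that for every arc with a model
\[ \min_iv(\xi f_i)=c\,l(M),\qquad \min_jv(\xi f'_j)=c'\bigl(r\,l(M)-a(M)\bigr). \]
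Moreover $P_1/xP_1$ defines a point of $G(k)$. If the first minimum is attained at $f_0$, the residues of the $\xi f_i/\xi f_0$ lie in the field of definition of this point.
\end{lemma}
\begin{proof}
Let $\mathcal L$ be the ample line bundle on $G$ from Theorem \ref{thm:BS}, and choose finitely many sections generating a power $\mathcal L^c$. The surjection $w$ defines a morphism $U\to G$, and the monomial filtration of $\Lambda^r$ trivializes the pullback of $\mathcal L$. The sections thus pull back to elements $f_i\in\mathcal O(U)=B$. Raising the sections to a power of $p$, we may assume that $f_i\in B_0$.

The monomial filtration of $P_0$ has quotients $k[[x]]$. The induced filtration of $P_1$ has quotients $x^{n_1}k[[x]],\dots,x^{n_\lambda}k[[x]]$, with $n_1+\dots+n_\lambda=l(M)$. By flatness, the image of $w$ over $\Lambda(V_\infty)$ is filtered with quotients $x^{n_j}V_\infty$. It is therefore admissible, and it defines a point of $G(V_\infty)$. This point agrees with $U\to G$ generically, and its special fiber is $P_1/xP_1$. In the above trivialization the pullback of $\mathcal L$ to $V_\infty$ is $x^{l(M)}V_\infty$, by multiplicativity of $\det$. So the $\xi f_i$ generate $x^{c\,l(M)}V_\infty$. The residues of their ratios are the ratios of the sections at the special point. The same construction applied to $w'$ gives $c'$ and the $f'_j$.
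\end{proof}

We next describe the data that a bad module leaves at the closed point of an arc. Let $k$ be a perfect field of characteristic $p$, and consider tuples
\[ \zeta=(h,E_1,E_2,E_3,Q)\in k^{n_0+m\lambda}\times G(k). \]
Put $P=\Lambda(k)^r$. We impose the following conditions.
\begin{enumerate}[label=(\alph*)]
\item $Q$ is a quotient $\psi:\Lambda(k)^m\to Q$ of $\Lambda(k)$-modules, and $(y^q\,|\,z^q\,|\,E_3)=\phi\psi$ for a map $\phi:Q\to P$, necessarily unique.
\item $H_0=\coker\phi$ and $H_1=\ker\phi$ have length $r$, the module $H_0$ is not cyclic, and the socle of $H_1$ is not simple.
\item $y^r\phi^{-1}(y^{d-r}P)=0$ and $z^r\phi^{-1}(z^{d-r}P)=0$.
\item For $i=1,2$ there is $\alpha_i\in k$ such that the columns of $E_i-[\alpha_i]$ lie in $\im\phi$.
\end{enumerate}
Locally on $G$ the kernel defining $Q$ has a basis, and the operations on truncated Witt vectors are polynomial. So these are first-order conditions on the coordinates of $\zeta$. By Chevalley's theorem they define, over algebraically closed fields, a constructible set $\cZ$ over $\F_p$. An $\F_t$-point of $\cZ$ satisfies the conditions over $\F_t$, by faithful flatness. For (d), note that $\alpha_i$ can be read off in the non-zero vector space $H_0/(y,z)H_0$, so it lies in $\F_t$.

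\begin{proposition}\label{prop:count}
We have $\dim\cZ\leq n_0+m\lambda-2$.
\end{proposition}
\begin{proof}
We count points over $k=\F_t$. Fix one of the $t^{n_0}$ choices of $h$ and lift it. Then $T=W(k)[[y,z]]/(p-h)$ is regular of dimension $2$, and $\Lambda(k)=T/(y^d,z^d)$. Fix also the isomorphism classes of $H_0$ and $H_1$. As there are at most $t^{r^2}$ surjections $P\to H_0$, the number of choices for $K=\im\phi$ is at most
\begin{equation}\label{eq:c1}
t^{r^2}/\#\Aut H_0.
\end{equation}
Fix $K$. By (d), the number of choices for $(E_1,E_2)$ is at most
\begin{equation}\label{eq:c2}
t^{2+2r(\lambda-r)}.
\end{equation}

It remains to count the pairs $(E_3,Q)$. Let $\tilde K\subseteq T^r$ be the preimage of $K$. It has rank $r$ and projective dimension at most $1$, so
\[ \#\Hom_T(\tilde K,H_1)=t^{r^2}\,\#\Ext^1_T(\tilde K,H_1). \]
Now $y^r$ and $z^r$ kill $H_0$ and $H_1$, and $d\geq2r$. Hence $\tilde K$ contains $(y^{d-r},z^{d-r})T^r$, and $\Hom_T(\tilde K,H_1)=\Hom_T(K,H_1)$.

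Let $0\to H_1\to Q\to K\to0$ be an extension satisfying (c), and let $\tilde\phi:\tilde Q\to\tilde K$ be its pullback. The kernel of $\tilde Q\to Q$ is $0\times(y^d,z^d)T^r$. By (c) it equals
\[ y^r\tilde\phi^{-1}(y^{d-r}T^r)+z^r\tilde\phi^{-1}(z^{d-r}T^r). \]
So the extension can be recovered from its pullback, and there are at most $\#\Ext^1_T(\tilde K,H_1)$ classes of such extensions.

For each of them there are at most $t^{2r^2+s\lambda}$ choices for $\psi$, since (a) prescribes the images of the first $2r$ basis vectors modulo $H_1$. The extension and $\psi$ determine $(E_3,Q)$. As $\psi$ is surjective, the automorphism group $\Hom_T(K,H_1)$ of the extension acts freely on the choices of $\psi$. For the same reason $\Aut H_1$ acts freely on the resulting isomorphism classes. Neither action changes $(E_3,Q)$. So the number of pairs $(E_3,Q)$ is at most
\begin{equation}\label{eq:c3}
\frac{\#\Ext^1_T(\tilde K,H_1)\;t^{2r^2+s\lambda}}{\#\Hom_T(K,H_1)\;\#\Aut H_1}=\frac{t^{r^2+s\lambda}}{\#\Aut H_1}.
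\end{equation}
The product of \eqref{eq:c1}, \eqref{eq:c2} and \eqref{eq:c3} is $t^{m\lambda+2}/(\#\Aut H_0\,\#\Aut H_1)$. Summing over $H_0$ and $H_1$ with Lemma \ref{lem:mass}, and then over $h$, we get $\#\cZ(\F_t)\leq4^rt^{n_0+m\lambda-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Take $h$ from a presentation of $S_0$, let $[\pi]=x^{\sigma_0}$ and $E_1=E_2=0$, and let $E_3$ be a presentation matrix of $M_0$. Since $y^q$ and $z^q$ kill $M_0$, this defines an arc $\xi_0$ with model $S_0$ and module $M_0$. Let $f_0$ and $f'$ attain the two minima of Lemma \ref{lem:minors} for $\xi_0$. Put $\tau=f_0/\pi^{cL}$ and
\[ C=B_0\bigl[\,(f_i/f_0)_i,\ \tau,\ \tau^{-1}\bigr]. \]
This is a domain of dimension $n_0+m\lambda+1$, and $\xi_0|_{B_0}$ extends to $C\to V_\infty$. As $M_0$ is bad, we have $v(\xi_0f')\leq\theta\,v(\xi_0\pi)$ with $\theta=c'(r-1-\delta)L$.

Lemma \ref{lem:rees} gives an injection $\xi:C\to k[[\varpi]]$, for some algebraically closed field $k$, with $v(\xi f')\leq\theta\,v(\xi\pi)$ and with center $\fP$ satisfying
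\begin{equation}\label{eq:dim}
\dim C/\fP=n_0+m\lambda.
\end{equation}
It defines an arc. Choose a model, with module $M$, and put $\sigma=v(\xi\pi)$.

\emph{The module $M$ is bad.} The definition of $C$ and Lemma \ref{lem:minors} give $l(M)=L\sigma$. The inequality for $f'$ then gives \eqref{eq:bad}. The width of $M$ is the length of $\coker(w)\otimes_{W(B)}W(k)$. It exceeds $r$ exactly when the first $r+1$ Witt coordinates of all elements of the zeroth Fitting ideal of the $W(B)$-module $\coker(w)$ vanish in $k$. This closed condition fails at the center of $\xi_0$, hence also at its generization $\fP$.

\emph{The tuple $\zeta$ formed by the residues of $h,E_1,E_2,E_3$ and by $Q=P_1/xP_1$ lies in $\cZ$.} Condition (a) holds because $\pi\in\fP$. The snake lemma gives an exact sequence
\[ 0\to M[x]\to P_1/xP_1\xrightarrow{\ \phi\ }P_0/xP_0\to M/xM\to0. \]
As $a(M)>l(M)$, the module $M$ is not cyclic and its socle is not simple. This gives (b).

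By the shape of $w$ we have $(y^q,z^q)M\subseteq x^\sigma M$. So $y^{d-r}=y^{qL}$ kills $M$, that is, $y^{d-r}P_0\subseteq P_1$. An element of $\phi^{-1}(y^{d-r}P)$ is therefore the sum of an element of $H_1$ and the class of an element of $y^{d-r}P_0$. Both are killed by $y^r$. The same applies to $z$, which proves (c).

Finally, $[\xi\pi]\equiv[\varepsilon]x^\sigma\bmod x^{\sigma+1}$ for some $\varepsilon\in k^\times$, and $y^qe_i=[\xi\pi]E_1e_i$ in $M$. By Lemmas \ref{lem:scalar} and \ref{lem:stable}(3) we get $E_1e_i=[\alpha/\varepsilon]e_i$ in $M/xM$ for all $i$. Likewise $E_2e_i=[\beta/\varepsilon]e_i$. This is (d).

By Lemma \ref{lem:minors}, the images in $k$ of all generators of $C$ other than $\tau^{\pm1}$ lie in the field of definition of $\zeta$. Proposition \ref{prop:count} now gives
\[ \dim C/\fP\leq\dim\cZ+1\leq n_0+m\lambda-1, \]
which contradicts \eqref{eq:dim}. So there is no counterexample over any frame, and the theorem follows.
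\end{proof}

\section{Proof of Theorem \ref{thm:second}}\label{sec:second}
We adapt the argument of \cite[Proposition 5.8]{Mar}, applying it along a chain of overrings. It rests on the commutative case of a theorem of Lenstra \cite[Theorem 5.7]{Mar}: a commutative algebra of dimension at least $4$ over a field $k$ either contains elements $b,b'$ with $1,b,b',bb'$ linearly independent, or equals $k\oplus V$ with $V^2=0$.

\begin{proof}[Proof of Theorem \ref{thm:second}]
By \cite[Corollary 5.6]{Mar}, the number $e=g(R)$ equals $\dim_k\tilde R/\fm\tilde R$, which is the multiplicity of $R$. A one-dimensional Cohen--Macaulay local ring whose embedding dimension equals its multiplicity satisfies $\fm^2=x\fm$ for some $x\in\fm$ \cite[Section 1]{Lip}. Then $R_1=x^{-1}\fm$ is a ring, and $l(H/xH)=l(\fm/x\fm)=e$ for every fractional ideal $H$.

Suppose we have rings $R=R_0\subsetneq R_1\subsetneq\dots\subsetneq R_j\subseteq\tilde R$, with $j\geq1$, such that for $i<j$ the ring $R_i$ is local with maximal ideal $xR_{i+1}$ and residue field $k$. Then $R_j/xR_j=R_j/\fm R_j$ is a $k$-algebra of dimension $e$.

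If this algebra is $k\oplus V$ with $V^2=0$, then $R_j$ is local with residue field $k$, and its maximal ideal satisfies $\fn^2\subseteq xR_j$. Equality would make $\fn$ invertible and force $e=2$. So $\fn^2\subseteq x\fn$, and the ring $R_{j+1}=x^{-1}\fn$ extends the chain. As $\tilde R/R$ is finite, this cannot go on forever. By Lenstra's theorem we reach an index $j$ and elements $b,b'\in R_j$ such that $1,b,b',bb'$ are independent in $R_j/xR_j$.

Put $\fc=x^jR_j$. The chain $R\supset xR_1\supset\dots\supset x^jR_j$ shows that $l(R/\fc)=j$. Let $I=R+Rb$ and $J=R+Rb'$. The modules $I/R$ and $J/R$ are cyclic and killed by $\fc$, so they have length at most $j$. For $0\leq i<j$, the elements $x^i,x^ib,x^ib',x^ibb'$ of $IJ$ are independent in $x^iR_j/x^{i+1}R_j$. Hence $l(IJ/\fc)\geq4j$, and
\[ N(IJ)\leq(\#k)^{-3j}<(\#k)^{-2j}\leq N(I)N(J).\qedhere \]
\end{proof}

It remains to pass from the local statements to the global ones. By \cite[Lemma 4.5]{Mar}, a maximal ideal $\fm$ of a number ring has $3$ generators if and only if $\dim_{R/\fm}\fm/\fm^2\leq3$.

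\begin{proof}[Proof of Theorem \ref{mainthm}]
Applying Theorem \ref{thm:first} to the localizations of $R$ shows that (i) implies (ii) and (iii).

Suppose that (i) fails at $\fm$, and let $k=R/\fm$. We imitate the classical example of four commuting $4\times4$ matrices. Choose an ideal $\fa$ with $\fm^2\subseteq\fa\subseteq\fm$ and $\dim_k\fm/\fa=4$, and identify the vector space $\fm/\fa$ with $\Mat_2(k)$. Let $M$ be the quotient of $(R/\fa)^2$ by the kernel of
\[ (\fm/\fa)^2\to k^2,\qquad(X,Y)\mapsto Xe_1+Ye_2. \]
Then $l(M)=4$, while $\Ann M=\fa$ has colength $5$. So (ii) fails.

If in addition $g(R)\leq4$, then $\dim_k\fm/\fm^2=g(R_\fm)=4$, and (iii) fails by Theorem \ref{thm:second}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Every maximal ideal of $\Z[X,Y]$ has $3$ generators, which gives the first claim. Let $R$ be an order of degree $4$, so that $g(R)\leq4$. If $R=\Z+pR'$, the maximal ideal $pR'$ needs $4$ generators. Conversely, suppose that a maximal ideal $\fm$ above $p$ needs $4$ generators. Since $\#(\fm/p\fm)=p^4$, we get $R/\fm=\F_p$ and $\fm^2=p\fm$. Then $R'=p^{-1}\fm$ is an order and $R=\Z+pR'$. Now apply Theorem \ref{mainthm}.
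\end{proof}

We close by showing that (iii) does not imply (i) when $g(R)=5$. The construction is a degree $5$ analogue of Lenstra's example \cite[Example 5.9]{Mar}.

\begin{example}\label{ex:degree5}
Let $A=\Z_{(p)}[\alpha]$, where $\alpha$ is a root of a monic integral polynomial of degree $5$ that is irreducible modulo $p$. This is a discrete valuation ring with residue field $\F_{p^5}$. Let $H\subset A$ be the preimage of an $\F_p$-hyperplane $\bar H\subset\F_{p^5}$ containing $1$. Put
\[ R=\Z_{(p)}+pH,\qquad R'=\Z_{(p)}+pA. \]
Then $R$ is local with maximal ideal $\fm=pH$, and we have $g(R)=5$ and $[R':R]=p$. As $\fm^2\subseteq p^2A$, the ideal $\fm$ needs at least $4$ generators.

Let $I$ and $J$ be fractional ideals. After scaling we may assume that both lie between $R$ and $A$. If one of them equals $R$, then $N(IJ)=N(I)N(J)$, so assume that neither does. We claim that $I\supseteq R'$. This is clear if $I\subseteq R'$. Otherwise $I$ contains an element $b$ whose residue $\bar b$ is not in $\F_p$. Then $\bar b$ generates $\F_{p^5}$, so $\bar H+\bar b\bar H=\F_{p^5}$ and $I\supseteq pH+pHb=pA$. The same holds for $J$.

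Let $i$ and $j$ be the dimensions of the images of $I$ and $J$ in $\F_{p^5}$. Then $[I:R]=p^i$ and $[J:R]=p^j$, while
\[ [IJ:R]\leq p^{\min(ij,5)}\leq p^{i+j}. \]
Hence $R$ is super-multiplicative.
\end{example}

\end{document}
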